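# Factorization of periods of Hilbert modular forms of arbitrary weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shimura's conjecture on the factorization of Petersson norms on quaternion algebras for every holomorphic Hilbert eigenform. The weights may equal one, they need not have the same parity, and no condition is imposed at the finite places. We also express all critical values of the Rankin–Selberg $L$-function of two such forms in terms of the resulting local periods, as Deligne's conjecture predicts. Both results are deduced from a four-term relation between Petersson norms.

## 1. Introduction

In [Shi83], Shimura conjectured that the Petersson norms of the quaternionic transfers of a Hilbert modular form are monomials in a single family of invariants, indexed by the real places. We recall this conjecture and its companion for critical $L$-values, and then state our results.

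Let $F$ be a totally real field of degree $d$, with adele ring $\mathbb A$ and set of real places $\Sigma$. A *holomorphic representation of weight* $k\in\mathbb Z_{\ge1}^\Sigma$ is a cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_2(\mathbb A)$ such that:

- its central character $\omega_\Pi$ has finite order;
- for $v\in\Sigma$, the component $\Pi_v$ is the discrete series of lowest weight $k_v$, or the limit of discrete series if $k_v=1$.

A finite set $S$ of places is *admissible* for $\Pi$ if it has even cardinality and $\Pi_v$ is square-integrable modulo the centre for all $v\in S$. In this case $\Pi$ has a Jacquet–Langlands transfer $\Pi^S$ to the quaternion algebra ramified exactly at $S$. Let $Q(\Pi,S)$ be the Petersson norm of a non-zero arithmetic form in $\Pi^S$ (§2.2). We write $a\sim b$ if $a/b\in\overline{\mathbb Q}^\times$.

**Conjecture A** (Shimura). *There are constants $Q_v(\Pi)\in\mathbb C^\times$, for $v\in\Sigma$, such that for every admissible $S$*
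$$Q(\Pi,S)\sim\prod_{v\in\Sigma\smallsetminus S}Q_v(\Pi).$$

For cohomological weights, that is, $k_v\ge2$ and all of the same parity, Harris [Har93] proved the conjecture when $\Pi$ is square-integrable at some finite place. Yoshida [Yos95] removed that hypothesis when all $k_v\ge3$. Related period relations in cohomological weight were obtained by Guitart and Molina [GM25], and by Lin [Lin17] for unitary groups. Ichino and Prasanna [IP16] proposed an integral refinement, which also covers forms of partial weight one.

A form with a weight one component does not occur in the Betti cohomology of any quaternionic Shimura variety, and in general no motive is known for it. We know of no earlier proof of the conjecture for all such forms, or for weights of mixed parity.

**Theorem A.** *Conjecture A holds for every holomorphic representation.*

Now let $\Pi$ and $\Pi'$ have weights $k$ and $l$. A *critical point* for $L(s,\Pi\times\Pi')$ is a number $t/2$, with $t\in\mathbb Z$, such that
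$$t\equiv k_v-l_v \pmod 2,\qquad 2-|k_v-l_v|\le t\le |k_v-l_v|\qquad(v\in\Sigma).$$
Deligne's conjecture for these values takes the following automorphic form (cf. [Shi83], [Har90b], [Yos95]).

**Conjecture B.** *The constants in Conjecture A can be chosen so that, for all $\Pi,\Pi'$ and every critical point $t/2$,*
$$L(\tfrac t2,\Pi\times\Pi')\in\overline{\mathbb Q}\cdot\pi^{td+\sum_v\max(k_v,l_v)}\prod_{k_v>l_v}Q_v(\Pi)\prod_{l_v>k_v}Q_v(\Pi').$$

When $k_v>l_v$ for all $v$, Shimura [Shi76], [Shi78] expressed these values in terms of $Q(\Pi,\emptyset)$. The mixed case was treated by Harris and Yoshida under the hypotheses recalled above.

**Theorem B.** *Conjecture B holds.*

All our relations hold up to algebraic factors. We make no claim about Galois equivariance or integrality. At the places of weight one, only the product of the $Q_v(\Pi)$ is meaningful.

### 1.1. A four-term relation for Petersson norms

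Both theorems rest on the following result, in which $\triangle$ denotes symmetric difference.

**Theorem 1.1.** *Let $S_1,S_2$ be admissible sets for $\Pi$ with no real place in common. Then*
$$Q(\Pi,S_1)\,Q(\Pi,S_2)\sim Q(\Pi,\emptyset)\,Q(\Pi,S_1\triangle S_2).$$

### 1.2. Outline of the proof

Let $K/F$ be a CM extension, and let $\theta(\chi)$ denote the automorphic induction of a Hecke character $\chi$ of $K$. A non-zero form cannot vanish on the whole Hecke orbit of a CM point. Waldspurger's formula therefore expresses $Q(\Pi,S_i)$ through a non-zero value $L(\frac12,\Pi\times\theta(\chi_i))$.

We have no control over the ramification of $\chi_1$ and $\chi_2$. However, we can always write $\chi_1=\psi_1\psi_2$ and $\chi_2=\psi_1\psi_2^c$. The product of the two values is then $L(\frac12,\Pi\times\theta(\psi_1)\times\theta(\psi_2))$, which Ichino's formula expresses through $Q(\Pi,S_1\triangle S_2)$. This gives Theorem 1.1. The use of triple products to compare Petersson norms goes back to Harris and Kudla [HK91].

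To isolate a single real place we pass to a totally real quadratic extension $F'/F$, following Yoshida's use of base change. A toric $L$-value over $F'$ is again a triple product value over $F$, so no simultaneous non-vanishing theorem is needed. We relate this value to Harris's coherent periods [Har90b]. We then eliminate the periods of the auxiliary forms by taking a cross ratio, a device used systematically by Chen [Che22].

Arithmetic forms are recalled in §2, and the two period formulas are made explicit in §3. Theorem 1.1 is proved in §4, and Theorems A and B in §5.

### 1.3. Notations

All $L$-functions are unitarily normalized and omit their archimedean factors. Global integrals use Tamagawa measures. The idele class group of $E$ is $C_E$.

For $x\in\mathbb Z^\Sigma$ we put $|x|=\sum_v|x_v|$. The indicator function of $J\subset\Sigma$ is $1_J$, and integers are identified with constant vectors. Products, signs and inequalities of vectors are taken componentwise.

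## 2. Arithmetic automorphic forms on quaternion algebras

Here we collect the results of Shimura that we need and define the invariants $Q(\Pi,S)$.

### 2.1. CM periods

Let $K/F$ be a totally imaginary quadratic extension, with character $\eta$ and conjugation $c$. Choose an embedding $\tau_v$ of $K$ above each $v\in\Sigma$. With $p_K$ denoting Shimura's period symbol, put
$$p(x,y)=\Big|p_K\Big(\sum_v x_v\tau_v,\sum_v y_v\tau_v\Big)\Big|,\qquad x,y\in\mathbb Z^\Sigma .$$
By [Shi98, Theorem 32.5], $p$ is bilinear modulo $\overline{\mathbb Q}^\times$, and replacing $\tau_v$ by its conjugate amounts to changing the signs of $x_v$ and $y_v$.

The same theorem describes the change of field. Let $F'/F$ be totally real, and let $p'$ be the symbol for $KF'$ with the embeddings above the $\tau_v$. Then
$$p'(x,\tilde y)\sim p(\operatorname{Res}x,y),\qquad\text{where }\ \tilde y_w=y_v\ (w\mid v),\quad (\operatorname{Res}x)_v=\sum_{w\mid v}x_w. \tag{2.1}$$

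A unitary Hecke character $\lambda$ of $K$ has *type* $m\in\mathbb Z^\Sigma$ if $\lambda_v(z)=(\tau_vz/|\tau_vz|)^{-m_v}$ for all $v\in\Sigma$. Its values on finite ideles are then algebraic. The central character of $\theta(\lambda)$ is $\eta\cdot\lambda|_{\mathbb A^\times}$. If $m\ne0$, then $\theta(\lambda)$ is holomorphic of weight $(|m_v|+1)_v$.

If $1\le t\le|m_v|$ and $t\equiv m_v \pmod 2$ for all $v$, then [Shi98, Theorem 32.12] gives
$$L(\tfrac t2,\lambda)\in\overline{\mathbb Q}\cdot\pi^{(td+|m|)/2}\,p(m,\operatorname{sgn}m). \tag{2.2}$$
The absolute value in $p$ is harmless here, because Shimura's theorem assigns the same period to $L(\frac t2,\lambda)$ and to its complex conjugate $L(\frac t2,\lambda^{-1})$. We also use the classical relations $\zeta_F(2)\sim\pi^{2d}$ and $L(1,\eta)\sim\pi^d$.

### 2.2. Arithmetic forms

Let $B$ be the quaternion algebra ramified at $S$, and put $J=S\cap\Sigma$. Identify $B_v$ with $\mathrm M_2(\mathbb R)$ for $v\in\Sigma\smallsetminus J$, and with the Hamilton quaternions inside $\mathrm M_2(\mathbb C)$ for $v\in J$, so that $B$ has algebraic entries. In the two cases respectively, put
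$$\varrho_v(\alpha)=\begin{pmatrix}\cos\alpha&\sin\alpha\\-\sin\alpha&\cos\alpha\end{pmatrix},\qquad \varrho_v(\alpha)=\operatorname{diag}(e^{i\alpha},e^{-i\alpha}).$$
A form has *type $n_v$ at $v$* if $\varrho_v(\alpha)$ acts on it by $e^{in_v\alpha}$. For $v\notin J$, let $R_v=\frac12\left(\begin{smallmatrix}1&i\\ i&-1\end{smallmatrix}\right)$ be the raising operator, and write $R^r=\prod_v R_v^{r_v}$.

Consider a cusp form on $B^\times(\mathbb A)$ that is invariant under the identity component of $F_\infty^\times$. It is *holomorphic of weight $k$* if:

- for $v\notin J$, it has type $k_v$ and is killed by the lowering operator;
- for $v\in J$, it spans copies of $\mathrm{Sym}^{k_v-2}$ under the norm one group $B_v^1$.

Such forms are sums of coordinates of classical vector-valued forms. We call a form *arithmetic* if it is a $\overline{\mathbb Q}$-linear combination of coordinates of forms that are $\overline{\mathbb Q}$-rational in Shimura's sense.

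We use the following facts from Shimura's theory ([Shi78], [Shi81], [Shi83]; see also [Har86]). They involve no parity or regularity condition on the weight.

**Proposition 2.1** (Shimura).

1. *At each level, the arithmetic forms give a $\overline{\mathbb Q}$-structure on the holomorphic forms of weight $k$. They are preserved by $\mathcal G=B^\times(\mathbb A_f)\times\prod_{v\in J}\big(B_v^1\cap \mathrm M_2(\overline{\mathbb Q})\big)$.*
2. *For $B=\mathrm M_2(F)$ they are the forms with algebraic Fourier coefficients. For $J=\Sigma$ they are the forms with algebraic values on $\mathcal G$.*
3. *A product of two arithmetic forms is a sum of arithmetic forms.*
4. *Let $K\subset B$, and let $g_\infty\in B_\infty^\times$ have algebraic entries and satisfy $g_v^{-1}zg_v=|\tau_vz|\,\varrho_v(\arg\tau_vz)$ for all $z\in K^\times$. Let $\varphi$ be arithmetic, let $r\ge0$ be supported outside $J$, and suppose that $R^r\varphi$ has type $n\in\mathbb Z^\Sigma$. Then for all $g_f\in B^\times(\mathbb A_f)$,*
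$$(R^r\varphi)(g_\infty g_f)\in\overline{\mathbb Q}\cdot\pi^{|r|}\,p_K\Big(\sum_{v\in\Sigma} n_v\tau_v,\sum_{v\notin J}\tau_v\Big).$$

An element $g_\infty$ as in (4) exists by the Skolem–Noether theorem.

**Lemma 2.2.** *Let $S$ be admissible for $\Pi$, and let $V$ be the space of holomorphic forms in $\Pi^S$.*

1. *The arithmetic forms in $V$ give a $\mathcal G$-stable $\overline{\mathbb Q}$-structure $V_0$. Every other such structure is a scalar multiple of $V_0$.*
2. *There is a constant $Q(\Pi,S)>0$ such that $\langle\varphi,\varphi'\rangle\in\overline{\mathbb Q}\cdot Q(\Pi,S)$ whenever $\varphi$ is a sum of arithmetic forms and $\varphi'\in V_0$.*

*Proof.* At a fixed level and weight, the unramified Hecke operators are commuting normal operators defined over $\overline{\mathbb Q}$. By strong multiplicity one, $V$ is one of their eigenspaces. Hence orthogonal projection onto $V$ preserves arithmeticity, and $V_0$ spans $V$.

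Since $V$ is irreducible and admissible under $\mathcal G$, Schur's lemma gives (1). It also shows that the invariant sesquilinear forms on $V$ make up a line, which is defined over $\overline{\mathbb Q}$ with respect to $V_0$. This gives (2). ∎

In particular, $V_0$ is spanned by pure tensors, and the finite components of $\Pi$ have models over $\overline{\mathbb Q}$. If $S\supset\Sigma$, then $Q(\Pi,S)\sim1$. We put
$$\Lambda(\Pi)=\pi^{-2d-|k|}L(1,\Pi,\mathrm{Ad}),\qquad P(\Pi,S)=\frac{\Lambda(\Pi)}{Q(\Pi,S)}.$$

## 3. Toric and trilinear periods

In this section we evaluate the formulas of Waldspurger and Ichino on arithmetic forms. We use the following local measures.

- At finite places, compact open subgroups have rational volume, and almost all maximal ones have volume $1$.
- Compact real groups have volume $1$.
- On $\mathrm{PGL}_2(\mathbb R)$ we use $\pi^{-1}y^{-2}dx\,dy$ times the probability measure on the circle.

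The adelic quotients of $K^\times/F^\times$ and $B^\times/F^\times$ then have rational volume. So the product measures are rational multiples of the Tamagawa measures.

The *normalized coefficient* of a vector $\varphi$ is the function $g\mapsto\langle g\varphi,\varphi\rangle/\langle\varphi,\varphi\rangle$.

**Lemma 3.1.** *Let $v$ be finite. Consider an integral, over $K_v^\times/F_v^\times$ or $B_v^\times/F_v^\times$, of a product of normalized coefficients of arithmetic forms and an algebraic-valued smooth character. If it converges absolutely, then it is algebraic.*

*Proof.* The integrand is smooth and algebraic-valued by Lemma 2.2. For a compact group the integral is a finite sum. Otherwise, decompose the group by the valuation or by the Cartan decomposition. By the asymptotics of matrix coefficients, we obtain finitely many convergent series whose terms are algebraic and eventually satisfy a linear recurrence. The sum of such a series is the value at $1$ of a rational function over $\overline{\mathbb Q}$. ∎

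The Euler factors that occur below, evaluated at $\frac12$ or $1$, are non-zero algebraic numbers. We put $\epsilon(B_v)=-1$ for $v\in S$, and $\epsilon(B_v)=1$ otherwise.

### 3.1. Toric periods

**Proposition 3.2.** *Let $S$ be admissible for $\Pi$, and suppose that no place of $S$ splits in $K$. Put $J=S\cap\Sigma$ and $u=1-1_J$. Let $n\equiv k \pmod 2$ satisfy $0\le n_v\le k_v-2$ on $J$ and $n_v\ge k_v$ outside $J$. Then there is a character $\chi$ of type $n$, with $\chi|_{\mathbb A^\times}=\omega_\Pi^{-1}$, such that*
$$\varepsilon(\tfrac12,\Pi_v\times\theta(\chi)_v)=(\omega_\Pi\eta)_v(-1)\,\epsilon(B_v)\quad\text{for all }v, \tag{3.1}$$
$$L(\tfrac12,\Pi\times\theta(\chi))\sim\pi^{d+\sum_v\max(k_v,n_v)}\,p(n,2u)\,P(\Pi,S). \tag{3.2}$$

*Proof.* Embed $K$ in $B$ and choose $g_\infty$ as in Proposition 2.1. Take a non-zero $\varphi_0\in V_0$ of type $n_v$ at each $v\in J$. Put $r=u(n-k)/2$ and $\varphi=R^r\varphi_0$. This is a non-zero form of type $n$.

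Since $B^\times$ is dense in $B_\infty^\times$, we have $\varphi(g_\infty g_f)\ne0$ for some $g_f$. After translating $\varphi_0$ we may assume that $g_f=1$. By Fourier analysis on the compact group $\mathbb A^\times K^\times\backslash\mathbb A_K^\times$, there is a character $\chi$ extending $\omega_\Pi^{-1}$ with
$$\mathcal P=\int\varphi(zg_\infty)\chi(z)\,dz\ne0 .$$
It necessarily has type $n$. By linearity we may take $\varphi_0$ to be a pure tensor. Equation (3.1) is now the theorem of Tunnell and Saito [Tun83], [Sai93].

Waldspurger's formula [Wal85] states that, up to a non-zero rational factor,
$$\frac{|\mathcal P|^2}{\langle\varphi,\varphi\rangle}=\frac{\zeta_F(2)\,L(\frac12,\Pi\times\theta(\chi))}{L(1,\eta)\,L(1,\Pi,\mathrm{Ad})}\prod_v\alpha_v .$$
Here $\alpha_v$ is the integral over $K_v^\times/F_v^\times$ of $\chi_v$ times the normalized coefficient of $g_\infty\varphi$. For finite $v$, it is further divided by the Euler factor of the displayed quotient.

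We have $\alpha_v=1$ at the real places and at almost all finite places. The remaining $\alpha_v$ are algebraic by Lemma 3.1, and non-zero because $\mathcal P\neq0$.

The integral $\mathcal P$ is a finite sum of CM values with algebraic coefficients. Proposition 2.1(4) therefore gives $|\mathcal P|^2\sim\pi^{2|r|}p(n,2u)$. The commutation relations in $\mathfrak{sl}_2$ give $\langle\varphi,\varphi\rangle\sim Q(\Pi,S)$. Since $|k|+2|r|=\sum_v\max(k_v,n_v)$, we obtain (3.2). ∎

The next formulas are essentially those of Shimura [Shi83]. We derive them in the generality needed here.

**Lemma 3.3.** *Let $\psi$ have type $a\ne0$. Let $S$ be admissible for $\theta(\psi)$, and put $J=S\cap\Sigma$. Then*
$$P(\theta(\psi),S)\sim\pi^{-\#J}\,p(a,2\cdot1_J\operatorname{sgn}a).$$
*If every $a_v$ is non-zero, then also $\Lambda(\theta(\psi))\sim\pi^{-d}p(a,2\operatorname{sgn}a)$.*

*Proof.* The right-hand sides do not depend on the choice of the $\tau_v$, so we may assume $a\ge0$. No place of $S$ splits in $K$, and $a_v\ge1$ on $J$.

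Apply Proposition 3.2 with $k=a+1$ and $n=a+2u-1$. We have
$$L(s,\theta(\psi)\times\theta(\chi))=L(s,\psi\chi)L(s,\psi^c\chi),$$
and the two characters have types $2a+2u-1>0$ and $2u-1$. Comparing (3.2) with (2.2) gives
$$\pi^{2d+|a|}\,p(a+2u-1,2u)\,P(\theta(\psi),S)\sim\pi^{d+|a|+|u|}\,p(2a+2u-1,1)\,p(2u-1,2u-1).$$
The first assertion follows by bilinearity. The second follows from (2.2) and the identity $L(1,\theta(\psi),\mathrm{Ad})=L(1,\eta)L(1,\psi/\psi^c)$. ∎

### 3.2. Trilinear periods

For a set $I$ of real places at which $B$ splits, let $\varphi^I$ be the right translate of $\varphi$ by $\prod_{v\in I}\operatorname{diag}(-1,1)_v$.

**Proposition 3.4.** *Let $\Pi_1,\Pi_2,\Pi_3$ be holomorphic of weights $k_1,k_2,k_3$, with at least two of them dihedral. Assume that their central characters have trivial product and that $L(\frac12,\Pi_1\times\Pi_2\times\Pi_3)\ne0$. Then the set $S$ of places where the local root number is $-1$ is admissible for each $\Pi_i$.*

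*Suppose further that $\Sigma\smallsetminus S=I_1\sqcup I_2\sqcup I_3$, where on $I_i$ the weight $k_i$ is the sum of the other two. Then there are arithmetic forms $\varphi_i\in\Pi_i^S$ such that $T=\int\varphi_1^{I_1}\varphi_2^{I_2}\varphi_3^{I_3}$ satisfies*
$$L(\tfrac12,\Pi_1\times\Pi_2\times\Pi_3)\sim\pi^{2d+|k_1|+|k_2|+|k_3|}\,|T|^2\prod_{i=1}^3\frac{\Lambda(\Pi_i)}{\langle\varphi_i,\varphi_i\rangle}. \tag{3.3}$$

*Proof.* By [HK04], the trilinear period is non-zero on the transfers to some quaternion algebra. By Prasad's dichotomy [Pra90], [Pra07], this algebra is ramified exactly at $S$.

For pure tensors, Ichino's formula [Ich08] states that, up to a non-zero rational factor,
$$\frac{|T|^2}{\prod_i\langle\varphi_i,\varphi_i\rangle}=\frac{\zeta_F(2)^2\,L(\frac12,\Pi_1\times\Pi_2\times\Pi_3)}{\prod_iL(1,\Pi_i,\mathrm{Ad})}\prod_v\beta_v .$$
Here $\beta_v$ is the integral over $B_v^\times/F_v^\times$ of the product of the three normalized coefficients, divided for finite $v$ by the Euler factor. It converges absolutely because two of the factors are tempered, and it equals $1$ for almost all $v$.

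Let $v$ be finite or in $S$. Since the period is not identically zero, the formula shows that $\beta_v$ vanishes only on the kernel of a non-zero trilinear form. Arithmetic vectors span, so we can choose them with $\beta_v\neq0$. This number is algebraic. For finite $v$ we use Lemma 3.1, and for real $v$ the integrand is a polynomial on $\mathrm{SU}(2)$ with algebraic coefficients.

Now let $v\in I_i$ and put $m=k_{i,v}$. Two of the vectors have lowest weight, and the third has highest weight $-m$. The product of their coefficients vanishes off the identity component. On the identity component it equals $(1-|w|^2)^m$, where $w$ is the corresponding point of the unit disc. This remains true when a weight equals one. Hence $\beta_v=4/(m-1)$, and (3.3) follows. ∎

## 4. Proof of the four-term relation

### 4.1. A factorization of Hecke characters

Let $F'$ be either $F\times F$ or a totally real quadratic extension of $F$, and let $\eta'$ be its character. Put $K'=K\otimes_FF'$, and let $\sigma$ be the involution of $K'$ over $K$. The algebra $K''$ fixed by $\sigma c$ is a CM quadratic extension of $F$.

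We order the two places of $F'$ above each $v\in\Sigma$, so that a type for $K'$ is a pair of elements of $\mathbb Z^\Sigma$.

**Lemma 4.1.** *Let $\omega$ be a Hecke character of $F$ of finite order. Let $\chi$ be a character of $C_{K'}$ of type $(a+b,a-b)$ whose restriction to $C_{F'}$ is $\omega^{-1}\circ\mathrm N_{F'/F}$. Then there are characters $\psi_1$ of $C_K$ and $\psi_2$ of $C_{K''}$, of types $a$ and $b$, such that*
$$\chi=(\psi_1\circ\mathrm N_{K'/K})(\psi_2\circ\mathrm N_{K'/K''}),\qquad \omega\cdot\omega_{\theta(\psi_1)}\omega_{\theta(\psi_2)}=1 .$$
*The type of $\psi_2$ refers to the embeddings of $K''$ induced by the first place above each $v$.*

*Proof.* Consider the homomorphism
$$C_{K'}\times C_F\longrightarrow C_K\times C_{K''},\qquad (y,x)\longmapsto(y^{1+\sigma}x,\ y^{1+\sigma c}x).$$
Since the idele classes of absolute value one form compact groups, this map has closed image and is open onto it.

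If $(y,x)$ lies in the kernel, then $y=y^c$. So $y\in C_{F'}$ and $x=\mathrm N_{F'/F}(y)^{-1}$. The character $(y,x)\mapsto\chi(y)\,(\omega^{-1}\eta')(x)$ is therefore trivial on the kernel. It thus comes from a unitary character $(\psi_1,\psi_2)$ of the target.

The characters of $K/F$ and $K''/F$ have product $\eta'$, so both required identities hold. The first identity forces the angular parts of $\psi_{1,v}$ and $\psi_{2,v}$ to be those of types $a_v$ and $b_v$. Their radial parts are $|z|^{-it_v}$ and $|z|^{it_v}$ for some $t_v\in\mathbb R$.

It remains to remove the radial parts. The character $\prod_v|x_v|^{it_v/2}$ is trivial on a subgroup of finite index in $\mathcal O_F^\times$. By Chevalley's theorem on congruence subgroups of units, it agrees on the identity component of $F_\infty^\times$ with a unitary Hecke character $\lambda$ of $F$. Multiply $\psi_1$ by $\lambda\circ\mathrm N$ and $\psi_2$ by $\lambda^{-1}\circ\mathrm N$. This preserves both identities. ∎

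Take $\omega=\omega_\Pi$. We have $\operatorname{Ind}_{K'}^F\chi=\operatorname{Ind}_K^F\psi_1\otimes\operatorname{Ind}_{K''}^F\psi_2$, and hence
$$L(s,\Pi\times\theta(\psi_1)\times\theta(\psi_2))=L(s,\Pi_{F'}\times\theta(\chi)). \tag{4.1}$$

Suppose that $\chi$ satisfies (3.1) over $F'$ for a set of places $S'$. The local root number on the left of (4.1) at $v$ is the product of those on the right over $w\mid v$. Indeed, the Langlands constant of a quadratic extension has order dividing four, and the induced representation has dimension four. The factors $(\omega_\Pi\eta)(-1)$ in (3.1) cancel, since $\mathrm N_{F'/F}(-1)=1$. Therefore:

$$\text{the triple product has root number $-1$ at $v$}\iff\text{$S'$ contains exactly one place above $v$.} \tag{4.2}$$

### 4.2. Proof of Theorem 1.1

Choose $K$ so that no place of $S_1\cup S_2$ splits in it. Put
$$J_i=S_i\cap\Sigma,\qquad u_i=1-1_{J_i},\qquad S=S_1\triangle S_2,\qquad J=J_1\sqcup J_2 .$$
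Apply Proposition 3.2 to $S_1$ and $S_2$, with
$$n_1=k-2+4u_1,\qquad n_2=k-2+2u_2 .$$
We obtain characters $\chi_1,\chi_2$. The product $\mathcal L$ of the two central values satisfies
$$\mathcal L\sim\pi^{2d+2|k|+2|u_1|}\,p(n_1,2u_1)\,p(n_2,2u_2)\,P(\Pi,S_1)\,P(\Pi,S_2). \tag{4.3}$$

Lemma 4.1, with $F'=F\times F$, gives $\chi_1=\psi_1\psi_2$ and $\chi_2=\psi_1\psi_2^c$. The types $a=(n_1+n_2)/2$ and $b=(n_1-n_2)/2$ are as follows.

| | $v\notin J$ | $v\in J_1$ | $v\in J_2$ |
|---|---|---|---|
| $a_v$ | $k_v+1$ | $k_v-1$ | $k_v$ |
| $b_v$ | $1$ | $-1$ | $2$ |

Thus $G=\theta(\psi_1)$ and $H=\theta(\psi_2)$ are holomorphic representations. Outside $J$, their weights are $k_v+2$ and $2$.

By (4.1) and (4.2), Proposition 3.4 applies to $(\Pi,H,G)$ with the set $S$ and with $I_3=\Sigma\smallsetminus J$. Formula (3.3) is unchanged if we rescale $\varphi_3$. By Lemma 2.2(1), we may rescale it so that the complex conjugate $\gamma$ of $\varphi_3^{I_3}$ is an arithmetic form in $(G^\vee)^S$.

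Then $T=\langle\varphi_1\varphi_2,\gamma\rangle\sim Q(G^\vee,S)$, by Proposition 2.1(3) and Lemma 2.2(2). Hence
$$\mathcal L\sim\pi^{4d+|k|+|a|+|b|}\,P(\Pi,S)\,P(H,S)\,\frac{\Lambda(G)^2}{P(G^\vee,S)} .$$
We have $a>0$, $\ 2-1_J=u_1+u_2$ and $1_J\operatorname{sgn}b=u_1-u_2$. Lemma 3.3 therefore gives
$$\mathcal L\sim\pi^{2d+|k|+|a|+|b|}\,p(a,2u_1+2u_2)\,p(b,2u_1-2u_2)\,P(\Pi,S). \tag{4.4}$$

The table shows that $|a|+|b|=|k|+2|u_1|$. So the powers of $\pi$ in (4.3) and (4.4) agree. The CM periods agree by bilinearity. We conclude that
$$P(\Pi,S_1)\,P(\Pi,S_2)\sim P(\Pi,S_1\triangle S_2). \tag{4.5}$$
The case $S_1=S_2=\emptyset$ recovers the classical relation $\Lambda(\Pi)\sim Q(\Pi,\emptyset)$. With this relation, (4.5) is the assertion of the theorem. ∎

Taking $S_1=S_2$ in (4.5), we also obtain
$$P(\Pi,S)\sim1\qquad\text{if }S\cap\Sigma=\emptyset. \tag{4.6}$$

## 5. Applications to the conjectures of Shimura and Deligne

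If $F=\mathbb Q$, put $Q_\infty(\Pi)=Q(\Pi,\emptyset)$. Theorem A then follows from (4.6), and Theorem B is Shimura's theorem [Shi76]. From now on we assume $d\ge2$.

Fix a totally real quadratic extension $F'/F$. For $I\subset\Sigma$, let $\tilde I$ be the set of places of $F'$ above $I$, and put $I'=\Sigma\smallsetminus I$.

If $k_v\ge2$ for some $v$, then $\Pi$ is not induced from $F'$, so $\Pi_{F'}$ is cuspidal. For such $v$ we define
$$Q_v(\Pi)=P\big(\Pi_{F'},\widetilde{\{v\}}\big)^{1/2}.$$
If there are places of weight one, we choose positive numbers $Q_v(\Pi)$ at those places so that $\prod_{v\in\Sigma}Q_v(\Pi)=\Lambda(\Pi)$.

Relation (4.5) over $F'$ gives
$$P(\Pi_{F'},\tilde I)\sim\prod_{v\in I}Q_v(\Pi)^2\qquad\text{if $k_v\ge2$ on $I$}. \tag{5.1}$$
Lemma 3.3 over $F'$, together with (2.1), gives
$$Q_v(\theta(\psi))\sim\pi^{-1}p(a,2\cdot1_{\{v\}})\qquad\text{if $\psi$ has type $a$ with $a_v>0$}. \tag{5.2}$$

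### 5.1. Coherent periods

The arguments of this subsection are due to Harris [Har90b]. We repeat them to check that they apply in all weights.

Let $Y=\mathrm{GL}_2(F)^+\backslash(\mathfrak H^\Sigma\times\mathrm{GL}_2(\mathbb A_f))/U$ for a sufficiently small level $U$. For $\kappa\in\mathbb Z^\Sigma$, let $\mathcal E^\kappa$ be the line bundle with automorphy factor $\prod_v(c_vz_v+d_v)^{\kappa_v}\det_v^{-\kappa_v/2}$.

Each component of $Y$ is a quotient of $\mathfrak H^\Sigma$ by a congruence subgroup of $\mathrm{SL}_2(F)$. Hence $Y$ and $\mathcal E^\kappa$ have models over $\overline{\mathbb Q}$, characterized by Fourier expansions, for every $\kappa$. The action of $\mathrm{GL}_2(\mathbb A_f)$ preserves these models, because the factors $\det_v^{1/2}$ are algebraic on $\mathrm{GL}_2(F)^+$.

Let $X$ be a smooth toroidal compactification with boundary $D$. Let $H^q_!(\kappa)$ be the limit over $U$ of the images of $H^q(X,\mathcal E^\kappa(-D))$ in $H^q(X,\mathcal E^\kappa)$. By [Har90a]:

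- the two groups are computed by Dolbeault forms of rapid decay and of moderate growth, respectively;
- every class in $H^q_!(\kappa)$ has a square-integrable harmonic representative;
- harmonic cusp forms inject into $H^q_!(\kappa)$.

Suppose that $k_v\ge2$ on $I$. Put $\kappa_v=2-k_v$ on $I$ and $\kappa_v=k_v$ on $I'$. A holomorphic form $\varphi\in\Pi$ defines the harmonic form
$$\xi_\varphi=\varphi^I\!\left(\begin{pmatrix}y&x\\0&1\end{pmatrix}g_f\right)\prod_{v\in I'}y_v^{-k_v/2}\bigwedge_{v\in I}y_v^{k_v/2-2}d\bar z_v .$$

Since $\kappa_v\le0$ on $I$, every harmonic form arising from $\Pi$ involves $d\bar z_v$ for all $v\in I$. The additional harmonic forms at the places of weight one therefore occur only in degrees greater than $\#I$.

By strong multiplicity one, the classes $[\xi_\varphi]$ thus make up the whole $\Pi_f$-isotypic part of $H_!^{\#I}(\kappa)$. By Lemma 2.2(1), there is a constant $\nu(\Pi,I)\in\mathbb C^\times$ such that
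$$\pi^{-\#I}\nu(\Pi,I)^{-1}[\xi_\varphi]\ \text{ is defined over }\overline{\mathbb Q}\text{ for all arithmetic }\varphi\in\Pi .$$
We have $\nu(\Pi,\emptyset)\sim1$. For $\mu$ of finite order, $\mu\circ\det$ is locally constant on $Y$ with algebraic values, so
$$\nu(\Pi\otimes\mu,I)\sim\nu(\Pi,I). \tag{5.3}$$

**Lemma 5.1.** *Let $\varphi\in\Pi$ and $\varphi'\in\Pi'$ be arithmetic, with $k_v\ge2$ on $I$ and $l_v\ge2$ on $I'$. Let $h$ be a holomorphic modular form of weight $m\ge0$, not necessarily cuspidal, with algebraic Fourier coefficients and central character $(\omega_\Pi\omega_{\Pi'})^{-1}$. Suppose that*
$$k=l+m+2r\ \text{ on }I,\qquad l=k+m+2r\ \text{ on }I',$$
*where $r\ge0$, and $r_v=0$ whenever $m_v=0$. Then*
$$\pi^{-|r|}\int R^{r1_{I'}}\varphi^I\cdot R^{r1_I}\varphi'^{\,I'}\cdot h\ \in\ \overline{\mathbb Q}\cdot\nu(\Pi,I)\,\nu(\Pi',I').$$

*Proof.* Define a differential operator $\mathcal D(f,f')$ on local sections of the two bundles as follows. In the variable $z_v$, take the $r_v$-th Rankin–Cohen bracket of $(f',h)$ if $v\in I$, and of $(f,h)$ if $v\in I'$. Then multiply the three factors. The result is a section of $\mathcal E^2$.

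The operator has rational coefficients in the vector fields $(2\pi i)^{-1}\partial/\partial z_v$. These preserve algebraic Fourier expansions and are logarithmic along $D$. So $\mathcal D$ is defined over $\overline{\mathbb Q}$. It takes values in $\mathcal E^2(-D)=\Omega_X^d$ as soon as one of its arguments vanishes on $D$.

Followed by the trace on $H^d(X,\Omega^d_X)$, it therefore induces a $\overline{\mathbb Q}$-rational pairing between the two groups $H_!$. On Dolbeault representatives, the trace is a non-zero algebraic multiple of $\pi^d$ times the Tamagawa integral.

A Rankin–Cohen bracket is unchanged if each derivative is replaced by the Maass–Shimura operator $-R_v/4\pi$. Its coefficients are non-zero and alternate in sign. For $v\in I$ we have $R_v\varphi^I=0$. Integration by parts then moves every $R_v$ from $h$ to $\varphi'^{\,I'}$, after which all terms have the same sign. The same holds on $I'$ with the two forms exchanged.

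The pairing of $[\xi_\varphi]$ with $[\xi_{\varphi'}]$ is thus a non-zero algebraic multiple of $\pi^d$ times the expression in the lemma. ∎

Suppose that all $k_v\ge2$, and take $\Pi'=\Pi^\vee$ and $h=1$. The integral is then the Petersson product of $\varphi$ with the complex conjugate of $\varphi'^{\,\Sigma}$, which has algebraic Fourier coefficients. Using (5.3), we obtain
$$\nu(\Pi,I)\,\nu(\Pi,I')\sim\Lambda(\Pi)\qquad\text{for every }I\subset\Sigma. \tag{5.4}$$

**Lemma 5.2.** *Let $t/2$ be critical for $L(s,\Pi\times\Pi')$, and put $I=\{v:k_v>l_v\}$. Then*
$$L(\tfrac t2,\Pi\times\Pi')\in\overline{\mathbb Q}\cdot\pi^{td+\sum_v\max(k_v,l_v)}\,\nu(\Pi,I)\,\nu(\Pi',I').$$

*Proof.* First let $t\ge1$. Let $h$ be the value at $s=t/2$ of the Eisenstein series in Jacquet's integral [Jac72]. We take the Schwartz function to be algebraic-valued at the finite places, and $(x+iy)^te^{-\pi(x^2+y^2)}$ at the real places. Since $d\ge2$, the form $h$ is holomorphic of parallel weight $t$ and has algebraic Fourier coefficients [Shi78, §3].

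We unfold the integral in Lemma 5.1. The Tamagawa measure contributes $\pi^{-d}$. For suitable arithmetic data, the finite places contribute a non-zero algebraic multiple of $L(\frac t2,\Pi\times\Pi')$.

Let $v\in I$, and drop the subscript $v$. Up to non-zero rational factors, the two Whittaker functions are
$$y^{k/2}e^{-2\pi y}\qquad\text{and}\qquad y^{l/2}L_r^{(l-1)}(4\pi y)e^{-2\pi y},$$
where $L_r^{(l-1)}$ is the Laguerre polynomial. Put $j=k-r-1\ge1$. Including the factor $\pi^{-r}$, the contribution of $v$ is
$$\pi^{-r-t}\,\Gamma(t)\int_0^\infty y^{j}L_r^{(l-1)}(4\pi y)e^{-4\pi y}\,\frac{dy}y=(-1)^r\,\pi^{-r-t}(4\pi)^{-j}\,\frac{\Gamma(j)\Gamma(t+r)}{r!}\sim\pi^{1-t-k}.$$
The places of $I'$ are symmetric. This proves the lemma for $t\ge1$.

For $t\le0$ we use the functional equation. The $\varepsilon$-factor is algebraic, and the quotient of the Gamma factors is $\sim\pi^{2d(t-1)}$. The dual $L$-function is that of a twist of finite order, so the assertion follows from (5.3). ∎

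### 5.2. Factorization of the coherent periods

**Proposition 5.3.** *Let $I$ and $I'$ be non-empty. Suppose that $k_v\ge2$ on $I$, that $l_v\ge2$ on $I'$, and that the parity of $k_v-l_v$ does not depend on $v$. Then*
$$|\nu(\Pi,I)\,\nu(\Pi',I')|\sim\prod_{v\in I}Q_v(\Pi)\prod_{v\in I'}Q_v(\Pi').$$

*Proof.* Fix $K$ and a large even integer $N$. Put
$$(a_v,b_v)=(k_v-2,\,0)\ \text{ on }I,\qquad (a_v,b_v)=(k_v+N,\,N)\ \text{ on }I'.$$
Apply Proposition 3.2 over $F'$ to $\Pi_{F'}$, the set $\tilde I$ and the type $(a+b,a-b)$. By (2.1) and (5.1), the resulting central value $\mathcal L$ satisfies
$$\mathcal L\sim\pi^{2d+2\sum_Ik_v+2\sum_{I'}a_v}\,p(a,2\cdot1_{I'})^2\prod_{v\in I}Q_v(\Pi)^2 .$$

By Lemma 4.1 and (4.1), we have $\mathcal L=L(\frac12,\Pi\times G\times H)$. Here $G=\theta(\psi)$, with $\psi$ a character of $K$ of type $a$, and $H$ is induced from $K''$. The representations $G$ and $H$ are holomorphic of weights $a+1$ and $b+1$. By (4.2), all local root numbers are $+1$.

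On $I$, the weight of $\Pi$ is the sum of the other two. On $I'$, the same is true of the weight of $G$. Proposition 3.4 and Lemma 5.1, with $r=0$, give
$$\mathcal L\sim\pi^{2d+2\sum_Ik_v+2\sum_{I'}(a_v+1)}\,|\nu(\Pi,I)\,\nu(G,I')|^2 .$$
Comparing the two expressions, we get
$$|\nu(\Pi,I)\,\nu(G,I')|\sim\pi^{-\#I'}p(a,2\cdot1_{I'})\prod_{v\in I}Q_v(\Pi). \tag{5.5}$$

The same argument applies to $\Pi'$ and $I'$. It gives $G'=\theta(\psi')$, where the type $a'$ of $\psi'$ equals $l_v-2$ on $I'$ and $l_v+N$ on $I$, and
$$|\nu(G',I)\,\nu(\Pi',I')|\sim\pi^{-\#I}p(a',2\cdot1_I)\prod_{v\in I'}Q_v(\Pi'). \tag{5.6}$$

For large $N$, we have $a'_v-a_v\ge3$ on $I$ and $a_v-a'_v\ge3$ on $I'$. These differences all have the same parity. Let $t_0\in\{2,3\}$ have that parity. Then $t_0/2$ is critical for
$$L(s,G'\times G)=L(s,\psi\psi')\,L(s,\psi\psi'^c),$$
and the value there is non-zero because $t_0/2\ge1$. By (2.2),
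$$L(\tfrac{t_0}2,G'\times G)\sim\pi^{t_0d+\sum_v\max(a_v,a'_v)}\,p(a+a',1)\,p(a-a',1_{I'}-1_I).$$
Lemma 5.2 now gives
$$\nu(G',I)\,\nu(G,I')\sim\pi^{-d}\,p(a,2\cdot1_{I'})\,p(a',2\cdot1_I). \tag{5.7}$$
Multiplying (5.5) by (5.6) and dividing by the absolute value of (5.7) proves the proposition. ∎

Suppose that all $k_v\ge2$. Since $d\ge2$, we can apply the proposition with $\Pi'=\Pi$ and compare it with (5.4). This yields
$$\Lambda(\Pi)\sim\prod_{v\in\Sigma}Q_v(\Pi). \tag{5.8}$$
If some $k_v=1$, then (5.8) holds by definition.

### 5.3. Proof of Theorem B

Put $I=\{v:k_v>l_v\}$ and $\mathcal L=L(\frac t2,\Pi\times\Pi')$. We may assume $\mathcal L\ne0$. Its complex conjugate is
$$\overline{\mathcal L}=L\big(\tfrac t2,\Pi\times\Pi'\otimes(\omega_\Pi\omega_{\Pi'})^{-1}\big).$$
By Lemma 5.2 and (5.3), we have $\mathcal L\sim\overline{\mathcal L}$. Hence
$$\mathcal L\sim|\mathcal L|\sim\pi^{td+\sum_v\max(k_v,l_v)}\,|\nu(\Pi,I)\,\nu(\Pi',I')| .$$

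If $I$ and $I'$ are non-empty, Proposition 5.3 gives the theorem. If $I=\Sigma$, we use instead $\nu(\Pi',\emptyset)\sim1$ together with (5.4) and (5.8). The case $I=\emptyset$ is symmetric. ∎

### 5.4. Proof of Theorem A

Let $S$ be admissible for $\Pi$, and put $J=S\cap\Sigma$. By (5.8), it suffices to show that
$$P(\Pi,S)\sim\prod_{v\in J}Q_v(\Pi). \tag{5.9}$$
For $J=\emptyset$ this is (4.6). For $J=\Sigma$ it follows from $Q(\Pi,S)\sim1$ and (5.8).

In the remaining cases, choose $K$ so that no place of $S$ splits in it. Put $u=1-1_J$ and $n=k-2+2u$. Proposition 3.2 gives a character $\chi$ of type $n\ne0$ with
$$L(\tfrac12,\Pi\times\theta(\chi))\sim\pi^{d+|k|}\,p(n,2u)\,P(\Pi,S).$$

The representation $\theta(\chi)$ has weight $k_v-1$ on $J$ and $k_v+1$ outside $J$. So $\frac12$ is critical. By §5.3 and (5.2),
$$L(\tfrac12,\Pi\times\theta(\chi))\sim\pi^{d+|k|+|u|}\cdot\pi^{-|u|}\,p(n,2u)\prod_{v\in J}Q_v(\Pi).$$
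Comparing the two expressions gives (5.9). ∎
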